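# Orbit closures of large automorphism groups of projective surfaces are semi-algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cantat and Dujardin proved that on a Zariski-general Wehler K3 surface, every orbit closure is finite, a totally real analytic surface, or the whole surface. We prove this for every smooth Wehler surface with finite projections, and we identify the middle case: it is a union of components of the real locus of a real form. We also bound the number of periodic points uniformly. It follows that the action is minimal on an open dense set of parameters of full measure. The classification extends, off the periodic curves, to every non-elementary group that contains a parabolic element and is not of Kummer type. No expansion hypothesis is needed.

## 1. Introduction

Let $X$ be a smooth complex projective surface. A group $\Gamma\subset\operatorname{Aut}(X)$ is *non-elementary* if its image in $\mathrm{GL}(H^2(X,\mathbf Z))$ contains a non-abelian free group. An automorphism is *parabolic* if its action on $H^2$ is virtually unipotent and of infinite order.

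Let $\mathcal W_0\subset\mathbf P^{26}$ be the family of smooth surfaces of degree $(2,2,2)$ in $(\mathbf P^1)^3$ whose three projections to $(\mathbf P^1)^2$ are finite. On these *Wehler surfaces* we take $\Gamma=\langle\sigma_1,\sigma_2,\sigma_3\rangle$, the group generated by the three covering involutions.

### Previous results

* **Orbit closures.** The first main theorem of Cantat and Dujardin in [CD3, Thm 1.1] concerns $X$ in a dense Zariski open set $\mathcal W_{\exp}\subset\mathcal W_0$. It gives a finite set $F$ and a possibly singular, totally real *analytic* surface $Y$ such that every orbit closure lies in $F$, is a union of components of $Y$, or equals $X$. The general version [CD3, Thm 10.1], which extends [CD2, Thm E], treats tori, K3 and Enriques surfaces. It assumes that there is no invariant curve and that the tangent action along every finite orbit is non-elementary. These theorems do not identify $Y$ or say when it is empty.
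* **Finite orbits.** Each $X\in\mathcal W_0$ has finitely many finite orbits, and a very general one has none [CD1]. Corvaja–Tsimerman–Zannier [CTZ] and Dolce–Tropeano [DT] proved non-density results on a fixed variety by unlikely intersections. Uniform bounds in families are asked for in [FLST, Question 1.3].
* **Measures.** Invariant measures are classified in [CD2]. Roda [R] proves the invariance of hyperbolic stationary measures, under hypotheses recalled in §8.

### New results

An *adapted real structure* on $X\in\mathcal W_0$ is a map $c_1\times c_2\times c_3$ preserving $X$, where each $c_i$ is conjugate under $\mathrm{PGL}_2(\mathbf C)$ to complex conjugation. In suitable coordinates, $X$ then has a real equation and the fixed locus is $X(\mathbf R)$. Thus $X$ has such a structure exactly when it belongs to
$$\mathcal R=\mathrm{PGL}_2(\mathbf C)^3\cdot\mathcal W_0(\mathbf R).$$

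**Theorem A.** *There is an integer $N$ such that (1) and (2) hold for **every** $X\in\mathcal W_0$.*

1. *The set $F$ of points with finite orbit has at most $N$ elements.*
2. *$X$ has finitely many adapted real structures. Let $x\notin F$. If $x$ is fixed by one of them, $\tau$, then $\overline{\Gamma x}$ is a union of connected components of the smooth real algebraic surface $\operatorname{Fix}(\tau)$. Otherwise $\overline{\Gamma x}=X$.*

*Moreover:*

3. *The set $\mathcal Z=\{X:F\ne\emptyset\}$ is a proper Zariski closed subset of $\mathcal W_0$, and $\mathcal R$ is semi-algebraic of real codimension at least $17$. If $X\notin\mathcal Z\cup\mathcal R$, then **every** orbit is dense in $X$.*

Example 8.2 gives surfaces in $\mathcal W_0$ on which the uniform expansion used in [CD3] fails.

For the general statement, let $\Gamma$ be non-elementary with a parabolic element. Let $D$ be the union of the $\Gamma$-periodic irreducible curves, which are finite in number, and put $X^\circ=X\setminus D$.

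We say that $(X,\Gamma)$ is *of Kummer type* if some finite étale cover of $X^\circ$ is birational to an abelian surface. A finite index subgroup of $\Gamma$ then comes from an affine action on that abelian surface. Some such exclusion is necessary: $\mathrm{SL}_2(\mathbf Z)$ has infinitely many finite orbits on the square of an elliptic curve.

**Theorem B.** *Let $X$ be any smooth complex projective surface. Let $\Gamma\subset\operatorname{Aut}(X)$ be non-elementary, contain a parabolic element, and not be of Kummer type.*

1. *The group $\pi_1(X^\circ)$ is finite, and so is the set $F$ of points of $X^\circ$ with finite orbit.*

*Let $\tilde X$ be the equivariant compactification (§2) of the universal cover $\tilde X^\circ$ of $X^\circ$. Let $\tilde\Gamma$ be the group of all lifts of elements of $\Gamma$.*

2. *Only finitely many antiholomorphic birational involutions of $\tilde X$ commute with a finite index subgroup of $\tilde\Gamma$. The fixed locus of each in $\tilde X^\circ$ is empty or a smooth totally real surface with finitely many connected components. Call the images of these components in $X^\circ$ the **sheets**.*
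3. *Let $x\in X^\circ\setminus F$. If $x$ lies on a sheet $S$, the closure of $\Gamma x$ in $X^\circ$ is the finite union of sheets $\Gamma S$. Otherwise $\Gamma x$ is dense in $X$.*

*In particular, the orbit closure of every point of $X^\circ$ is semi-algebraic. If $D=\emptyset$, the involutions in (2) are regular, so they are real structures on $\tilde X$.*

Compared with [CD3, Thm 10.1], Theorem B makes no assumption on finite orbits and allows invariant curves and rational surfaces. It also replaces analytic surfaces by real loci.

**Corollary C.** *If $X\in\mathcal W_0\setminus(\mathcal Z\cup\mathcal R)$, the canonical volume $\mathrm{vol}_X$ is the only $\Gamma$-invariant probability measure. If $\nu$ is a probability measure whose support is finite and generates $\Gamma$, then from every starting point almost every $\nu$-random trajectory equidistributes to $\mathrm{vol}_X$.*

The last sentence uses the preprint [R]; nothing else here does. We do not compute $N$, and we do not treat groups without parabolic elements.

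### Method

As in [CD2], we use that a parabolic element translates the fibres of a genus one fibration. On a proper closed invariant set, this forces certain ratios of elliptic integrals to be real. The new step is to view these conditions, for four fibrations at once, as an atypical intersection in $X\times\overline X$. An Ax–Schanuel argument then produces an algebraic relation, and invariance turns this relation into the graph of a real structure. Isolated points are excluded by the relative Manin–Mumford theorem, in the spirit of [CTZ, DT].

## 2. Reduction to the simply connected case

We use the following standard facts. For (P1) and (P2), see [CD2, §3] and [CD3, §§6.1, 9.1]. Multiple fibres count as singular.

**(P1)** A parabolic automorphism $g$ permutes the fibres of a genus one fibration $p:X\to B$. Any divisor class fixed by a power of $g$ is orthogonal to the fibre class. A non-elementary group does not preserve the fibration.

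**(P2)** If $X$ is not a torus, some power of $g$ is a *twist*: it acts by a translation on every smooth fibre. Locally on the base, write the translation as $t=a\omega_1+b\omega_2$, where $(\omega_1,\omega_2)$ is a basis of periods and $a,b$ are real. Then $(a,b)$ is not constant on any open set.

**(T)** A dominant morphism of smooth connected varieties induces a map of fundamental groups with image of finite index. For an open immersion this map is onto, and its kernel is normally generated by meridians of the removed divisors.

Fix a parabolic $g\in\Gamma$ with fibration $p$. Let $B^\circ$ be the set of regular values of $p$.

**Lemma 2.1.** *An irreducible curve is $\Gamma$-periodic if and only if it is contracted by all the fibrations $p\circ\gamma^{-1}$, $\gamma\in\Gamma$. Finitely many of these fibrations suffice for this test. The periodic curves are finite in number, lie in singular fibres, and have linearly independent classes.*

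*Proof.* Periodic curves are contracted, by (P1). Two distinct fibrations have fibre classes with $f\cdot f'>0$. So the curves contracted by both are components of singular fibres, and there are finitely many. The curves contracted by all the fibrations therefore form a finite invariant set, which is cut out by finitely many of the fibrations.

Suppose $P\equiv P'$, where $P,P'$ are effective, supported on $D$, and have no common component. Then $P^2\ge0$ and $P\cdot(f+f')=0$. The Hodge index theorem gives $P=P'=0$. ∎

Let $X'^\circ\to X^\circ$ be a connected finite étale cover, and let $\Gamma'$ be the group of lifts of elements of $\Gamma$. Since $\pi_1(X^\circ)$ has finitely many subgroups of each index, the image of $\Gamma'$ has finite index in $\Gamma$. The *equivariant compactification* $q:X'\to X$ is the minimal resolution of the normalization of $X$ in $\mathbf C(X'^\circ)$.

The group $\Gamma'$ acts on $X'$. It is non-elementary, because of its action on $q^*H^2(X)$. Lifts of parabolic elements are parabolic, since degree growth can be measured with the pull-back of an ample class. The union of the $\Gamma'$-periodic curves is $q^{-1}(D)$.

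**Proposition 2.2.** *If $\pi_1(X^\circ)$ is infinite, then $(X,\Gamma)$ is of Kummer type.*

*Proof.* Let $p'=p\circ\gamma^{-1}$ be a fibration distinct from $p$. Let $L,L'\subset\pi_1(X^\circ)$ be the images of the fundamental groups of smooth fibres of $p$ and $p'$. The fibre group is normal in $\pi_1(p^{-1}B^\circ)$, which surjects onto $\pi_1(X^\circ)$. So $L$ is abelian and normal, and likewise $L'$.

A smooth fibre of $p'$ dominates $B$. By (T) and the homotopy sequence of $p$ over $B^\circ$, the group $LL'$ has finite index in $\pi_1(X^\circ)$. It is nilpotent, being a product of two abelian normal subgroups.

An infinite finitely generated nilpotent group has infinite abelianization. Hence the cover corresponding to $LL'$ has $b_1(X'^\circ)>0$. Consider the exact sequence
$$0\to H^1(X',\mathbf Q)\to H^1(X'^\circ,\mathbf Q)\to\bigoplus_{C\subset q^{-1}D}\mathbf Q\,C\to H^2(X',\mathbf Q).$$
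The last map is injective by Lemma 2.1, so $b_1(X')>0$. A surface with a non-elementary group is birational to $\mathbf P^2$ or to a K3, Enriques or abelian surface [CD4, Thm 1.3]. Only the last has $b_1>0$. ∎

For the universal cover, $\tilde\Gamma\to\Gamma$ is onto. When this cover is finite it is proper, so it maps orbit closures onto orbit closures. It therefore suffices to prove Theorem B upstairs.

**In §§3–7 we assume that $X^\circ$ is simply connected.** Then $X$ is simply connected and $B=\mathbf P^1$. We replace $g$ by a power that is a twist.

## 3. Independent twists

Let $E\to B^\circ$ be the Jacobian elliptic scheme of $p$. The twist $g$ is translation by an algebraic section $s$ of $E$, of infinite order. There are two cases.

* *Non-isotrivial case.* The $j$-invariant is non-constant. The monodromy of $E$ then has finite index in $\mathrm{SL}_2(\mathbf Z)$.
* *Isotrivial case.* The monodromy acts on a fixed curve $\mathbf C/\Lambda$ by twelfth roots of unity. On the finite cover $B'\to B^\circ$ that kills it, $s$ is a morphism to $\mathbf C/\Lambda$, non-constant by (P2). The form $\alpha=s^*dz=dt$ is nonzero and holomorphic on the compactification of $B'$. We view $\alpha$ as a multivalued form on $B^\circ$, which the monodromy multiplies by those roots of unity.

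In both cases the monodromy is non-trivial. In the second case this is because $\mathbf P^1$ has no nonzero holomorphic $1$-form.

Given $\gamma_1,\dots,\gamma_n\in\Gamma$, put
$$g_i=\gamma_ig\gamma_i^{-1},\qquad p_i=p\circ\gamma_i^{-1},\qquad U=\bigcap_i p_i^{-1}(B^\circ)\subset X^\circ .$$

**Lemma 3.1.** *For every $n$, the $\gamma_i$ can be chosen so that:*

1. *the fibrations $p_i$ are pairwise distinct;*
2. *the rational monodromy representations of the $p_i^*E$ on $U$ are pairwise non-isomorphic;*
3. *in the isotrivial case, any local branches of $p_1^*\alpha,\dots,p_n^*\alpha$ are linearly independent over $\mathbf C$.*

*Proof.* Since $X^\circ$ is simply connected, $\pi_1(p^{-1}B^\circ)$ is normally generated by meridians of curves not contained in $D$. This group surjects onto $\pi_1(B^\circ)$. So $p^*E$ has non-trivial monodromy around some component $C\not\subset D$ of a singular fibre.

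The orbit of $C$ is infinite. Choose the $\gamma_i$ inductively so that $C_i=\gamma_iC$ lies in no singular fibre of $p_j$ for $j<i$. A meridian of $C_i$ then acts non-trivially for $p_i^*E$, and trivially for $p_j^*E$ when $j<i$. This gives (1) and (2).

For (3), suppose $\sum_{j\le i}c_jp_j^*\alpha=0$ with $c_i\ne0$. Continue this relation along a meridian of $C_i$ and subtract. We get $c_i(\zeta-1)p_i^*\alpha=0$ with $\zeta\ne1$, a contradiction. ∎

Fix $\gamma_1,\dots,\gamma_4$ as in the lemma. Using Lemma 2.1, add $\gamma_5,\dots,\gamma_m$ so that every curve contracted by $p_1,\dots,p_m$ lies in $D$. From now on, $U$ is defined using all $m$ fibrations.

Call an object *twist-periodic* if it is invariant under a positive power of each of $g_1,\dots,g_m$. Fibre classes are nef, so (P1) gives:

$$\text{an effective divisor with twist-periodic class is supported on }D.\tag{3.1}$$

### Rotation functions

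On a disc in $B^\circ$, fix a holomorphic logarithm $t$ of $s$. A *rotation function* is a holomorphic function
$$\rho=\frac{t-r\omega_2}{\omega_1},$$
where $r\in\mathbf Q$ and $(\omega_1,\omega_2)$ is any basis of periods. There are countably many of them.

If $t=a\omega_1+b\omega_2$, then $\rho(w)$ is real exactly when $b(w)=r$, and in that case $\rho(w)=a(w)$. By (P2), no rotation function is a real constant.

Any equation $ka+lb=n$, with $k,l,n\in\mathbf Z$ and $(k,l)\neq(0,0)$, takes the form $b=r$ after a change of basis. By Kronecker's theorem, $g$ therefore acts minimally on the fibre over $w$ unless some rotation function is real at $w$. In particular, $g$ acts minimally on almost every fibre.

The next lemma is a form of the compactness argument used in [CD2, §8].

**Lemma 3.2.** *Let $K\ne X$ be closed and $\Gamma$-invariant. Let $i\le4$ and $w_0\in B^\circ$. Near $w_0$, the set $p_i(K)$ is contained in the union of finitely many sets $\{\rho\in\mathbf R\}$, with $\rho$ a rotation function.*

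*Proof.* Suppose not. Since $a,b$ are locally bounded, there are points $x_n\in K$ with $w_n=p_i(x_n)\to w_0$ and
$$ka(w_n)+lb(w_n)\notin\mathbf Z\qquad\text{whenever }0<|k|+|l|\le n.$$
Let $H_n\subset\mathbf R^2/\mathbf Z^2$ be the closed subgroup generated by $(a(w_n),b(w_n))$. Each non-trivial Fourier coefficient of its Haar measure vanishes for large $n$. So $H_n$ converges to the whole torus.

As $K$ contains $x_n+H_n$, it contains the fibre $p_i^{-1}(w_0)$. This curve meets every fibre of $p_j$, for $j\ne i$, $j\le4$. Since $g_j$ is minimal on almost every fibre, $K=X$. This is a contradiction. ∎

## 4. Torsion

We use the relative Manin–Mumford theorem.

**Theorem 4.1** (Gao–Habegger [GH, Thm 1.1]). *Let $\mathcal A$ be an abelian scheme of relative dimension $n\geq 1$ over a smooth irreducible quasi-projective complex variety. Let $V\subset\mathcal A$ be an irreducible subvariety such that $\bigcup_{k\in\mathbf Z}[k]V$ is Zariski dense in $\mathcal A$. If the fibrewise torsion points are Zariski dense in $V$, then $\dim V\ge n$.*

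We need it only for products of elliptic schemes, a case due to Kühne [K]. For the passage from $\overline{\mathbf Q}$ to $\mathbf C$, see also the appendix of [CTZ].

**Corollary 4.2.** *Let $M$ be smooth, irreducible and quasi-projective. Let $E_1,\dots,E_n$, with $n>\dim M$, be elliptic schemes over $M$ with pairwise non-isomorphic rational monodromy representations. Let $s_i$ be a section of $E_i$ of infinite order. Then the set of points where all the $s_i$ are torsion is not Zariski dense in $M$.*

*Proof.* An isogeny over $\mathbf C(M)$ would identify the monodromy representations over a Zariski open set, and hence over $M$ by (T). So the generic fibres are pairwise non-isogenous over $\mathbf C(M)$.

In the generic fibre of $\prod E_i$, take the Zariski closure of the multiples of $(s_1,\dots,s_n)$. Its identity component is an abelian subvariety over $\mathbf C(M)$ that surjects onto each factor. By Poincaré reducibility it is the whole product. Now apply Theorem 4.1 to the image of the section. ∎

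**Lemma 4.3.** *The set $F$ is finite. Every infinite orbit in $X^\circ$ of a finite index subgroup of $\Gamma$ contains a point of $U$ that is not periodic under at least one of $g_1,g_2,g_3$.*

*Proof.* By Lemma 3.1 and Corollary 4.2, the points of $U$ that are periodic under all of $g_1,g_2,g_3$ are not Zariski dense. On the other hand, an infinite subset of $X^\circ$ that is invariant under a finite index subgroup is Zariski dense. Otherwise its Zariski closure would contain a periodic curve meeting $X^\circ$. Both assertions follow. ∎

## 5. From real rotation numbers to an algebraic relation

Let $\overline X$ be $X$ with the conjugate complex structure, and put $\mathbb X=X\times\overline X$. This is a projective fourfold on which $\Gamma$ acts diagonally. For $K\subset X$, let $\operatorname{cl}(K)$ be the Zariski closure of $\{(x,x):x\in K\}$ in $\mathbb X$.

**Proposition 5.1.** *Let $x\in U$. For $i=1,\dots,4$, let $\rho_i$ be a rotation function near $p_i(x)$, and put $u_i=\rho_i\circ p_i$. Then $x$ has a neighbourhood $O$ such that*
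$$\operatorname{cl}\{y\in O: u_1(y),\dots,u_4(y)\in\mathbf R\}\ne\mathbb X .$$

The next two lemmas are versions of the Ax–Schanuel arguments of Ax [A] and of Blázquez-Sanz, Casale, Freitag and Nagloo [BCFN]. We include the short proofs. Submanifolds are only assumed to be locally closed.

**Lemma 5.2.** *Let $V$ be a smooth irreducible variety. Let $\theta$ be an algebraic $1$-form on $V$, with values in a finite-dimensional complex Lie algebra, such that $d\theta(\xi,\eta)=[\theta(\xi),\theta(\eta)]$. Suppose that $\theta$ pulls back to zero on a connected, Zariski dense complex submanifold $A$. Then $\theta$ takes its values in a Lie subalgebra $\mathfrak h$ with $\dim\mathfrak h\le\dim V-\dim A$.*

*Proof.* We may restrict to the Zariski open set where $\theta$ has maximal rank; $A$ remains connected. If $\xi$ is a local holomorphic vector field in $\ker\theta$, then
$$L_\xi\theta=i_\xi d\theta+d(\theta(\xi))=0.$$
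So the algebraic map $v\mapsto\theta(T_vV)$, with values in a Grassmannian, has zero derivative along $\ker\theta$. It is therefore constant on $A$, and by Zariski density it is constant on $V$.

Call its value $\mathfrak h$. Since $\theta$ is $\mathfrak h$-valued, so is $d\theta$, and hence $\mathfrak h$ is a subalgebra. The inequality follows from $TA\subset\ker\theta$. ∎

**Lemma 5.3.** *Let $M$ be a smooth irreducible variety, and let $\Omega$ be a matrix of algebraic $1$-forms on $M$. Let $\Phi$ be a local invertible holomorphic solution of $d\Phi=\Phi\Omega$. Let $G$ be the Zariski closure of its monodromy group, and assume that $\mathfrak g=\operatorname{Lie}G$ is perfect.*

*If $A$ is a connected complex submanifold of the domain of $\Phi$ that is Zariski dense in $M$, then the Zariski closure of the graph of $\Phi|_A$ has dimension at least $\dim G+\dim A$.*

*Proof.* Let $V\subset M\times\mathrm{GL}_n$ be the smooth locus of this closure, and let $Q$ be the matrix coordinate. Put $c=Q\Phi^{-1}$, a multivalued function on $V$. The form
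$$\theta=dc\,c^{-1}=(dQ-Q\Omega)Q^{-1}$$
is algebraic and satisfies the hypotheses of Lemma 5.2 along the graph. Let $\mathfrak h$ be the resulting subalgebra. Let $H$ be the corresponding connected Lie subgroup, which need not be closed.

Take a loop in $V$ based on the graph, where $c=1$. Along the loop, $c$ stays in $H$. If the projected loop changes $\Phi$ into $\mu\Phi$, the final value of $c$ is $\mu^{-1}$. Since $V\to M$ is dominant, (T) shows that $H$ contains a finite index subgroup of the monodromy group.

So the Lie algebra $\hat{\mathfrak h}$ of the Zariski closure of $H$ contains $\mathfrak g$. By Chevalley's theorem [B, Cor. 7.9], $[\hat{\mathfrak h},\hat{\mathfrak h}]=[\mathfrak h,\mathfrak h]$. Hence $\mathfrak g=[\mathfrak g,\mathfrak g]\subset\mathfrak h$, and Lemma 5.2 gives the inequality. ∎

*Proof of Proposition 5.1.* Near $(x,x)$, the equations
$$u_i(y)=\overline{u_i(y')},\qquad i=1,\dots,4,\tag{5.1}$$
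define a complex analytic subset of $\mathbb X$ with finitely many irreducible components. It suffices to show that none of them is Zariski dense.

Suppose one is, and let $A$ be a small connected open piece of its smooth locus. Then $A$ is Zariski dense and $\dim A\ge1$. We may take $A$ inside any given dense Zariski open set.

**Isotrivial case.** Here $du_i$ is a nonzero constant multiple of a branch of $p_i^*\alpha$. On a connected finite étale cover $V$ of $U\times\overline U$, the four closed forms
$$\theta_i=du_i(y)-d\overline{u_i(y')}$$
are single-valued and algebraic. They vanish on a lift of $A$, which is Zariski dense in $V$.

Apply Lemma 5.2 with the abelian Lie algebra $\mathbf C^4$. It shows that $(\theta_1,\dots,\theta_4)$ takes values in a subspace of dimension at most $3$. So the $\theta_i$, and hence the $du_i$, are linearly dependent over $\mathbf C$. This contradicts Lemma 3.1(3).

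**Non-isotrivial case.** Choose a Weierstrass equation for $E$ over $\mathbf C(w)$, and compute periods and logarithms with its invariant differential. We recall three classical facts (see [M]):

* The periods solve a second order equation $\mathcal L\omega=0$ with coefficients in $\mathbf C(w)$.
* The logarithm satisfies $\mathcal Lt\in\mathbf C(w)$.
* The Wronskian $\omega_1\omega_2'-\omega_2\omega_1'$ is a nonzero element of $\mathbf C(w)$.

After shrinking $B^\circ$, and $U$ with it, the invertible matrix
$$\Psi=\begin{pmatrix}\omega_1&\omega_1'&0\\ \omega_2&\omega_2'&0\\ t&t'&1\end{pmatrix}$$
therefore satisfies $d\Psi=\Psi\Omega_0$ with $\Omega_0$ algebraic. Its monodromy acts on the left by integer matrices in the group
$$J=\left\{\begin{pmatrix}P&0\\ v&1\end{pmatrix}:P\in\mathrm{SL}_2(\mathbf C),\ v\in\mathbf C^2\right\}.$$
This group has dimension $5$, and its Lie algebra $\mathfrak j$ is perfect.

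*The monodromy of $\Psi$ is Zariski dense in $J$.* This is well known; here is a proof. The Zariski closure surjects onto $\mathrm{SL}_2$. The kernel is an invariant subspace of $\mathbf C^2$, so it is $0$ or $\mathbf C^2$.

Suppose it is $0$. By semisimplicity, the monodromy fixes a row vector $(-a_0,-b_0,1)$. This is a rational linear condition, so we may take $a_0,b_0\in\mathbf Q$. For a common denominator $n$, the function $\ell=n(t-a_0\omega_1-b_0\omega_2)$ is a single-valued logarithm of $ns$.

For each $k\geq1$, the section $\exp(\ell/k)$ is then a single-valued $k$-division point of $ns$. So it is defined over $\mathbf C(w)$. The group $E(\mathbf C(w))$ is finitely generated, by the Lang–Néron theorem. Hence $ns=0$, a contradiction.

*The product.* Put $M=U\times\overline U$. Let $\Psi_i$ be the branch of $\Psi\circ p_i$ formed from the basis and logarithm that define $\rho_i$. Let $\Phi$ be the block diagonal matrix with the eight blocks $\Psi_i(y)$ and $\overline{\Psi_i(y')}$, $i\le4$.

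Any two of the eight underlying maps from $M$ to $B^\circ$ or its conjugate are jointly dominant. By (T), the Lie algebra $\mathfrak g\subset\mathfrak j^8$ of Lemma 5.3 surjects onto every pair of factors.

This forces $\mathfrak g=\mathfrak j^8$, by Ribet's lemma. Indeed, fix $i$. For each $k\ne i$, the ideal $\{\xi\in\mathfrak g:\xi_k=0\}$ surjects onto the $i$-th factor. The iterated bracket of these seven ideals lies in the $i$-th factor, and equals it because $\mathfrak j$ is perfect.

By Lemma 5.3, the field generated on $A$ by $\mathbf C(M)$ and the entries of $\Phi$ has transcendence degree at least $8\cdot5+1=41$.

We now bound the same degree from above. The field $\mathbf C(M)$ contributes $4$. Each block contributes at most $5$, by the Wronskian relation. The four equations (5.1) express the logarithms $t\circ p_i(y)$ in terms of the periods and the conjugate blocks. So the degree is at most $4+40-4=40$. This is a contradiction. ∎

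## 6. Invariant subvarieties of $X\times\overline X$

Call a subvariety of $\mathbb X$ *symmetric* if it is preserved by $(y,y')\mapsto(y',y)$. Each irreducible component of a set $\operatorname{cl}(K)$ is the Zariski closure of the points of $K$ that it contains. So each such component is symmetric.

Let $\Sigma$ be the set of antiholomorphic birational involutions of $X$ that commute with a positive power of each of $g_1,\dots,g_m$. For $\tau\in\Sigma$, let $Z_\tau\subset\mathbb X$ be the closure of its graph, and put
$$Y_\tau=\{x\in X^\circ:(x,x)\in Z_\tau\}.$$

**Lemma 6.1.** *Let $Z\subsetneq\mathbb X$ be an irreducible, symmetric, twist-periodic subvariety of positive dimension that meets $X^\circ\times X^\circ$. Then $Z=Z_\tau$ for some $\tau\in\Sigma$.*

*Proof.* By symmetry, the two projections of $Z$ have the same image. This image is not a point, and by (3.1) it is not a curve. So both projections are onto, and $\dim Z$ is $2$ or $3$.

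Suppose $\dim Z=3$. For general $y'$, the curves $Z^{y'}=\{y:(y,y')\in Z\}$ all have the same class. This class is twist-periodic, because $\gamma Z^{y'}=Z^{\gamma y'}$ whenever $\gamma Z=Z$. By (3.1), $Z\subset D\times\overline X$, a contradiction.

So $\dim Z=2$. The branch divisor of the normalization of $X$ in $\mathbf C(Z)$ is twist-periodic, so it lies in $D$. By purity of the branch locus, this normalization is étale over $X^\circ$. As $X^\circ$ is simply connected, its degree is one.

By symmetry, both projections are birational. Thus $Z$ is the graph of a birational map $\tau:X\dashrightarrow\overline X$. Symmetry gives $\tau^2=\mathrm{id}$, and twist-periodicity gives $\tau\in\Sigma$. ∎

**Lemma 6.2.** *Each $\tau\in\Sigma$ is regular at every point of $Y_\tau$, and regular everywhere if $D=\emptyset$. If $Y_\tau$ is non-empty, it is a smooth totally real surface, closed in $X^\circ$, with finitely many connected components.*

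*Proof.* By Zariski's main theorem, either $\tau$ is regular at $x$, or the fibre of $Z_\tau$ over $x$ is a connected curve $\{x\}\times C$. There are finitely many such curves $C$. Their union is twist-periodic, so it lies in $D$. If $x\in Y_\tau$, the second case would give $x\in C\subset D$, which is impossible.

So near each of its points, $Y_\tau$ is the fixed locus of a local antiholomorphic involution. Such an involution is conjugate to complex conjugation on $\mathbf C^2$. Finally, $Y_\tau$ is semi-algebraic, so it has finitely many components. ∎

**Lemma 6.3.** *The set $\Sigma$ is finite.*

*Proof.* Let $\mathcal C$ be the group of birational maps of $X$ that commute with some positive powers of $g_1$ and $g_2$. If $\tau_0\in\Sigma$, then $\tau\mapsto\tau\tau_0$ embeds $\Sigma$ in $\mathcal C$. So it suffices to show that $\mathcal C$ is finite.

The Zariski closure of a very general orbit of $g_i^n$ is a fibre of $p_i$. So each $c\in\mathcal C$ permutes these fibres and induces $c_i\in\operatorname{Aut}(\mathbf P^1)$. The kernel of $c\mapsto(c_1,c_2)$ is finite, because $(p_1,p_2)$ is generically finite. It remains to show that there are finitely many possible $c_i$.

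In the non-isotrivial case, $c_i$ preserves the non-constant function $j$, which is enough.

In the isotrivial case, $c$ induces isomorphisms between general fibres that carry $ns(w)$ to $ns(c_iw)$, for some $n>0$. So $c_i$ preserves $\alpha^{12}$, which is a meromorphic section of $K_{\mathbf P^1}^{\otimes12}$, a bundle of degree $-24$. Its poles have order less than $12$, because $\alpha$ is holomorphic on a branched cover. Hence it has at least three poles. The map $c_i$ permutes them, which leaves finitely many possibilities. ∎

## 7. Proof of Theorem B

Part (1) is Proposition 2.2 together with Lemma 4.3.

Let $\Sigma_\Gamma$ be the set of antiholomorphic birational involutions that commute with a finite index subgroup of $\Gamma$. It is contained in $\Sigma$, so Lemmas 6.2 and 6.3 give part (2) and the statement for $D=\emptyset$. The sheets are the components of the $Y_\tau$ with $\tau\in\Sigma_\Gamma$, and $\Gamma$ permutes them.

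For part (3), let $\mathcal B\subset X^\circ$ be the set of points whose orbit is neither finite nor dense.

**Step 1. Every $x\in\mathcal B\cap U$ lies in $Y_\tau$ for some $\tau\in\Sigma$.**

Let $K=\overline{\Gamma x}$. Every point of $U$ is recurrent under each $g_i$, since it lies on a compact torus on which $g_i$ is a translation. By Lemma 4.3, some point of $\Gamma x$ is recurrent but not periodic under some $g_i$. That point is not isolated in $K$, so neither is $x$.

For $y\in K$, the set $\operatorname{cl}(K\cap O)$ is the same for all sufficiently small neighbourhoods $O$ of $y$, by Noetherianity. Call it $Z(y)$. Then $Z(\gamma y)=\gamma Z(y)$ for all $\gamma\in\Gamma$. The set $Z(x)$ has four properties.

* *It is not $\mathbb X$.* By Lemma 3.2, near $x$ the set $K$ is covered by finitely many sets of the kind considered in Proposition 5.1.
* *It is infinite*, because $x$ is not isolated in $K$.
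* *Each of its components contains $(x,x)$.* Otherwise, shrinking $O$ would remove that component.
* *It is twist-periodic.* Take $O$ open with $Z(x)=\operatorname{cl}(K\cap O)$, and take $n>0$ with $g_i^nx\in O$. Then $g_i^nZ(x)=Z(g_i^nx)\subset Z(x)$. Equality follows by Noetherianity.

So Lemma 6.1 applies to a component of $Z(x)$ of positive dimension. This gives $x\in Y_\tau$.

**Step 2. Every point of $\mathcal B$ lies on a sheet.**

By Step 1 and Lemma 6.3,
$$\operatorname{cl}(\mathcal B)\subset\big((X\setminus U)\times\overline X\big)\cup\bigcup_{\tau\in\Sigma}Z_\tau\ \ne\ \mathbb X .$$
The set $\operatorname{cl}(\mathcal B)$ is $\Gamma$-invariant. So each of its components is invariant under a finite index subgroup. Each component also contains a point of $\mathcal B$; it therefore meets $X^\circ\times X^\circ$ and is infinite. By Lemma 6.1 it equals some $Z_\tau$, and its invariance shows that $\tau\in\Sigma_\Gamma$.

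Now fix a sheet $S$. Its stabilizer $\Gamma_0$ has finite index in $\Gamma$. Replace $g$ by a power so that all the $g_i$ lie in $\Gamma_0$. This does not change their periodic points.

**Step 3. The closure $K\subset S$ of an infinite $\Gamma_0$-orbit in $S$ has non-empty interior in $S$.**

By Lemma 4.3, the orbit contains a point of $U$ that is not periodic under some $g_i$, $i\le3$. The closure of its $g_i$-orbit is a coset of an infinite closed subgroup of a smooth fibre. So $K$ contains a real analytic circle in that fibre.

Take $j\le3$ with $j\ne i$. The map $p_j$ is non-constant on that fibre. So the circle contains an open arc $I$ that $p_j$ embeds in a disc of $B^\circ$.

As $S$ is totally real, it contains no fibre. So $g_j$ is not minimal on any fibre over $p_j(I)$. By Baire's theorem, after shrinking $I$, a single rotation function $\rho=(t-r\omega_2)/\omega_1$ is real on $p_j(I)$. It is not constant, so it is irrational on a dense subset of $p_j(I)$.

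Let $n$ be a denominator of $r$. Then $g_j^n$ is translation by $n\rho\,\omega_1$. Hence $K$ contains the circle $z+\mathbf R\,\omega_1(p_jz)$ for a dense set of $z\in I$, and therefore for all $z\in I$.

The map $(z,\lambda)\mapsto z+\lambda\,\omega_1(p_jz)$ is an immersion of $I\times\mathbf R$ into the surface $S$. Its image is open in $S$ and contained in $K$.

**Step 4. With $K$ as in Step 3, $K=S$.**

The boundary of $K$ in $S$ is closed, is $\Gamma_0$-invariant, and has empty interior. By Step 3 it contains no infinite orbit. So it lies in the finite set $F$.

Thus $K\setminus F$ is non-empty, open and closed in the connected surface $S\setminus F$. Hence $K=S$.

Consequently, for $x\in S\setminus F$, the closure of $\Gamma x$ in $X^\circ$ is $\Gamma S$. Together with Step 2, this proves Theorem B. ∎

## 8. Wehler surfaces

Let $X\in\mathcal W_0$. It is a K3 surface, and $\Gamma$ is non-elementary with no periodic curve. For $\{i,j,k\}=\{1,2,3\}$, the product $\sigma_j\sigma_k$ is parabolic, with invariant fibration $\mathrm{pr}_i$ [CD3, §9.1]. On a smooth fibre it is a product of two involutions with rational quotient, so it is a translation. Theorem B therefore applies with $\tilde X=X^\circ=X$.

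### Proof of Theorem A(2)

An adapted real structure commutes with the three involutions, so it lies in $\Sigma_\Gamma$.

Conversely, let $\tau\in\Sigma_\Gamma$ have a fixed point. It is regular and commutes with a power of each $\sigma_j\sigma_k$. As in Lemma 6.3, it permutes the fibres of $\mathrm{pr}_i$, and so induces an antiholomorphic involution $c_i$ of $\mathbf P^1$. Each $c_i$ has a fixed point, so it is conjugate to complex conjugation. Hence $\tau$ is adapted, and Theorem B gives the statement. ∎

### Proof of Theorem A(1)

Let $T\subset\mathcal W_0$ be a smooth, irreducible, locally closed subvariety. By Noetherian induction, it suffices to bound $|F|$ on a dense Zariski open subset of $T$.

Let $\mathcal X\to T$ be the family of surfaces. The free product of three groups of order two acts fibrewise on $\mathcal X$ through the $\sigma_i$.

Put $n=\dim T+3$. On one member $X_0$ of the family, apply Lemma 3.1 to $g=\sigma_2\sigma_3$. This gives words $\gamma_1,\dots,\gamma_n$ in the $\sigma_i$. These words define fibrations $p_i:\mathcal X\to T\times\mathbf P^1$ on the whole family.

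Let $M\subset\mathcal X$ be the open set of points that lie on a smooth fibre of every $p_i$. It is smooth and irreducible of dimension $n-1$. Pulling back the relative Jacobians gives elliptic schemes $E_i$ over $M$. The maps $\gamma_ig\gamma_i^{-1}$ give sections $s_i$ of them.

The $s_i$ have infinite order and the monodromy representations are pairwise non-isomorphic, because this is already true on $M\cap X_0$. At a point of $M$ with finite orbit, all the $s_i$ are torsion. By Corollary 4.2, the Zariski closure $P\subset\mathcal X$ of the set of points with finite orbit is a proper subset.

The set $P$ is invariant. Over a dense open subset of $T$, its fibres are therefore proper invariant Zariski closed subsets of the corresponding surfaces. They are finite, because there is no periodic curve. The fibres of a quasi-finite morphism of varieties have bounded cardinality, which gives the bound. ∎

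### Proof of Theorem A(3)

Let $\Gamma_N$ be the intersection of the subgroups of index at most $N$ in the free product. It has finite index. By (1), $X\in\mathcal Z$ if and only if $\Gamma_N$ has a fixed point on $X$. This is a Zariski closed condition, since the family is proper. By [CD1, Thm A], $\mathcal Z\neq\mathcal W_0$.

The set $\mathcal R$ is the image of $\mathrm{PGL}_2(\mathbf C)^3\times\mathcal W_0(\mathbf R)$ under a semi-algebraic map. This map is invariant under a free action of $\mathrm{PGL}_2(\mathbf R)^3$. So
$$\dim_{\mathbf R}\mathcal R\le18+26-9=35=52-17.$$
The last assertion follows from (2). ∎

### Proof of Corollary C

On $X$, an ergodic invariant probability measure either has nowhere dense support or equals $\mathrm{vol}_X$ ([CD2, Thm A], as stated in [CD3, Thm 6.4]). Minimality excludes the first case.

Since there is no non-empty proper invariant algebraic subset, $\nu$ is uniformly expanding [CD3, Cor. 1.6]. So every ergodic stationary measure has a positive Lyapunov exponent. The two exponents sum to zero because the volume is invariant, so the measure is hyperbolic.

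Roda's theorem [R, Thm 1.1] assumes that $\nu$ is finitely supported and generates a non-elementary group with no invariant curve. It states that every hyperbolic ergodic stationary measure whose exponents have non-negative sum is invariant. So $\mathrm{vol}_X$ is the only stationary probability measure.

By Breiman's law of large numbers, for every starting point, almost surely all limits of the empirical measures are stationary. This proves equidistribution. ∎

For real $X\notin\mathcal Z$, [CD3, Cor. 1.6 and Thm 10.4] show in the same way that the real equidistribution theorem [CD3, Thm 1.2] holds with no exceptional starting point.

### Two complements

The first answers the first part of [FLST, Question 1.3]. Theorem A(1) answers the second part for smooth surfaces.

**Proposition 8.1.** *The number of points with finite orbit on the singular surfaces*
$$W_k:\ x^2+y^2+z^2+x^2y^2z^2+kxyz=0$$
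*in $(\mathbf P^1)^3$ is bounded independently of $k\in\mathbf C^*$.*

*Proof.* We check the properties used in the proof of Theorem A(1).

The forms $1+x^2y^2$, $kxy$ and $x^2+y^2$ have no common zero on $(\mathbf P^1)^2$. So the three projections are finite and the $\sigma_i$ are automorphisms. The general fibre of $\mathrm{pr}_1$ is the genus one curve
$$v^2=y^4+(x^2+x^{-2}-k^2/4)\,y^2+1.$$
Hence $W_k$ is irreducible and $\mathrm{pr}_1$ is non-isotrivial.

Put $L_i=\mathrm{pr}_i^*\mathcal O(1)$. Then $\sigma_1^*$ fixes $L_2$ and $L_3$, and $\sigma_1^*L_1=-L_1+2L_2+2L_3$; the formulas for $\sigma_2,\sigma_3$ are symmetric. The degrees $d_i=L_i\cdot C$ of an invariant curve would satisfy $d_1=d_2+d_3$ and its permutations. They would all vanish, so there is no periodic curve.

The same formulas give $((\sigma_3\sigma_1)^n)^*L_1\cdot L_1=8n^2$. So $\sigma_3\sigma_1$ has infinite order, and by symmetry so does $\sigma_2\sigma_3$. Moreover, any two of the fibrations $\mathrm{pr}_1\circ(\sigma_3\sigma_1)^n$ are jointly dominant. By (T), their joint monodromy has finite index in $\mathrm{SL}_2(\mathbf Z)^2$, so their monodromy representations are non-isomorphic.

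These fibrations replace those of Lemma 3.1, and the proof of Theorem A(1) applies. ∎

**Example 8.2 (uniform expansion fails on part of $\mathcal W_0$).** Consider the equations
$$P_2(y,z)\,x^2+P_1(y,z)\,x+P_0(y,z)=0,$$
where $P_1$ is arbitrary of bidegree $(2,2)$, and $P_0,P_2$ lie in the span of $y^2,z^2,y^2z,yz^2,y^2z^2$.

The base points of this linear system are $o=(0,0,0)$ and $o'=(\infty,0,0)$. A member is smooth at both when $P_1(0,0)\neq0$. By Bertini's theorem, a general member $X$ is smooth.

View the equation as a quadratic in any one of the three variables. One coefficient is arbitrary, and the other two vary independently in linear systems with finite base locus. So in general the three coefficients have no common zero, and $X\in\mathcal W_0$.

The involution $\sigma_1$ exchanges $o$ and $o'$, while $\sigma_2$ and $\sigma_3$ fix both points. In the local coordinates $(y,z)$, the three differentials are $\mathrm{id}$, $\operatorname{diag}(-1,1)$ and $\operatorname{diag}(1,-1)$. So $\{o,o'\}$ is a finite orbit with finite tangent action.

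No probability measure on $\Gamma$ is uniformly expanding on this $X$, and [CD3, Thm 10.1] does not apply to it. Theorem A does.
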